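\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newenvironment{pff}{{\em Proof:}}{\hfill$\Box$\medskip}

\newcommand{\ld}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ld}{\Lambda}
\newcommand{\uld}{{\underline{\lambda}}}
\newcommand{\umu}{{\underline{\mu}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\Og}{{\mathcal{O}}}
\renewcommand{\H}{{\mathcal{H}}}
\newcommand{\la}{{\langle}}
\newcommand{\ra}{{\rangle}}

\begin{document}
\begin{center}\textbf{Decomposition Matrices and Morita Classes of Blocks of\\ Symmetric Groups and Iwahori-Hecke Algebras}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
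\end{center}

\bigskip

\begin{abstract}
Scopes constructed Morita equivalences between $p$-blocks of symmetric groups of a fixed weight $w$, and tensoring with the sign representation provides further ones. We prove the converse. Over a complete discrete valuation ring of characteristic zero, these two constructions account for all pairs of Morita equivalent blocks of symmetric groups, apart from one coincidence at $p=2$, $w=3$. This gives the exact number of Morita equivalence classes for every $p$ and $w$.

The classification follows from a reconstruction theorem, valid for Iwahori-Hecke algebras over any field and in any quantum characteristic $\ell$. Except when $(\ell,w)=(2,3)$, the decomposition matrix of a block, with its labels erased, determines the Scopes class up to conjugation. We also obtain a Morita classification of blocks of $q$-Schur algebras over fields.
\end{abstract}

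\section{Introduction}

A block of a symmetric group, or of an Iwahori-Hecke algebra with quantum characteristic $\ell$, is labeled by an $\ell$-core and a weight $w$. Many of its invariants do not depend on the core. This is so for the invariant factors of the Cartan matrix. Following work of K\"ulshammer, Olsson and Robinson \cite{kor} and Hill \cite{h}, a formula for these in each block was conjectured by Bessenrodt and Hill \cite{bh} and proved by Evseev \cite{ev}. Enguehard \cite{en} showed that blocks of symmetric groups of equal weight are perfectly isometric, and Chuang and Rouquier \cite{cr} showed that they are derived equivalent.

The module category does depend on the core, and the question is how. Scopes \cite{sc} divided the $p$-blocks of weight $w$ into finitely many families of Morita equivalent blocks. Her equivalences exist over discrete valuation rings \cite{pu} and for Hecke algebras \cite{jo}. Richards \cite{ri} parametrized the families. Taking the sign representation into account, he bounded the number of Morita classes from above by
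\begin{equation}\label{count}
\frac1{2p}\binom{pw}{p-1}+\frac12\binom{\lfloor pw/2\rfloor}{\lfloor p/2\rfloor}.
\end{equation}
Lower bounds were taken up by Sambale \cite{sa}, who examined small cases and noticed a coincidence at $p=2$, $w=3$. We know of no earlier result which settles the question for all $p$ and $w$. One obstacle is that the decomposition numbers, which are the natural means of telling blocks apart, are unknown in general.

In this paper we show that the decomposition matrix determines the Scopes family up to conjugation, for all $\ell$ and $w$ with $(\ell,w)\ne(2,3)$; see Theorem~\ref{main}. We deduce the classification of blocks of symmetric groups up to Morita equivalence over a complete discrete valuation ring $\Og$ (Theorem~\ref{morita}). In particular, the bound (\ref{count}) is attained unless $(p,w)=(2,3)$. For $q$-Schur algebras we obtain a classification over fields (Corollary~\ref{schur}). For symmetric groups the ring $\Og$ is needed in our argument: we do not decide whether there are further Morita equivalences over its residue field, nor whether the Cartan matrix alone suffices.

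The starting point is that the span of the projective characters has a description by symmetric functions which is independent of the core, as in \cite{h,bh}. In section~\ref{short} we find the elements of this space with the fewest irreducible constituents, and use them to recognize certain rows of an unlabeled decomposition matrix. In section~\ref{order} we recover from these rows the order of the runners of the abacus. In section~\ref{dist} we recover the distances between the runners from the signs in the Murnaghan-Nakayama rule. The only decomposition numbers used in this reconstruction are those of weight one.

\section{Background and preliminaries}

\subsection{Blocks and the Abacus}
Let $\H_n$ be the Iwahori-Hecke algebra of $S_n$ over a field, with finite quantum characteristic $\ell\ge2$. The group algebra in characteristic $p=\ell$ is a special case. We regard a block $B$ as the set of partitions with a given $\ell$-core and weight $w$, and always assume $w\ge1$. Our general reference is \cite{ma}.

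A partition $\ld$ is displayed by beads at the positions $\ld_r-r+c$ ($r\ge1$), where $c$ is any fixed integer; the other positions are gaps. The runners are the residue classes modulo $\ell$. We label them by $1,\ldots,\ell$ in an arbitrary way. Let $g_i$ be the first gap on runner $i$ in the display of the core. Any $\ell$ pairwise incongruent integers occur in this way. For $i\ne k$ put
\[
n_{ik}=\lceil (g_k-g_i)/\ell\rceil .
\]
The \emph{top} and \emph{bottom} runners are those with the largest and the smallest $g_i$. Two runners with $g_k>g_i$ are \emph{far} if $n_{ik}\ge w$, and \emph{near} otherwise. A runner is \emph{isolated} if it is far from all others.

\begin{dfn}
Label the runners so that $g_1>\cdots>g_\ell$. The \emph{type} of $B$ is the array $(\min(n_{ik},w))_{k<i}$.
\end{dfn}

This is the pyramid of \cite{ri} in a different notation. Two blocks of weight $w$ lie in the same Scopes family if, and only if, they have the same type \cite[\S3]{ri}. For a fixed field and parameter, such blocks have the same decomposition matrix \cite{sc,jo}.

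The $\ell$-quotient identifies $B$ with the set of multipartitions $\uld=(\ld^{(1)},\ldots,\ld^{(\ell)})$ of $w$. We list only the nonempty components; thus $(a)_i(1^b)_j$ has a row on runner $i$ and a column on runner $j$. Transposing all partitions gives the conjugate block $B^t$. We label its runners so that $g_i$ is replaced by $\ell-1-g_i$. Transposition then acts on each component of $\uld$.

Let $\ep(\uld)$ be the $\ell$-sign. It is $(-1)^m$, where $m$ is the number of beads jumped over in passing from the core to $\uld$. Transposition multiplies it by $(-1)^{w(\ell-1)}$. We write $[P]$ for $1$ or $0$ according as the statement $P$ is true or false, and put
\[
R_i(a)=\sum_{k:\,g_k>g_i}\min(a,n_{ik}).
\]

\begin{lem}\label{signs}
Let $g_k>g_i$ and $a+c=w$ with $a,c\ge0$. Then $\ep((a)_i(c)_k)=(-1)^m$, where
\[
m=R_i(a)+R_k(c)+[\,n_{ik}\le a<n_{ik}+c\,].
\]
\end{lem}

\begin{pff}
In the core, the last bead of runner $i$ jumps over $R_i(a)$ beads when it moves $a$ steps. Move the bead on runner $k$ first. Its old position lies on the way of the other bead exactly when $n_{ik}\le a$, and its new position does so exactly when $n_{ik}+c\le a$.
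\end{pff}

\subsection{Decomposition Matrices}
Let $D(B)=([S^\ld:D^\mu])$, where $\ld,\mu\in B$ and $\mu$ is $\ell$-regular. Its rows are nonzero and nonnegative. We use the following standard facts.

\begin{itemize}
\item[(D1)] $[S^\mu:D^\mu]=1$, and $[S^\ld:D^\mu]\neq0$ implies $\mu\trianglerighteq\ld$.
\item[(D2)] Transposing the row labels identifies $D(B)$ with $D(B^t)$, up to a permutation of the columns.
\item[(D3)] Regard the columns as combinations of Schur functions $s_\ld$. Their $\Q$-span consists of the combinations of the $s_\ld$, $\ld\in B$, which are killed by all $p_{r\ell}^\perp$, $r\ge1$. For symmetric groups this is the vanishing of projective characters on $p$-singular classes. For Hecke algebras see \cite{llt,ar} and \cite[Chapter 6]{ma}.
\item[(D4)] If $\ld_1=\mu_1$, then $[S^\ld:D^\mu]$ is unchanged when both first rows are removed \cite{ja,do}. If $w=1$, then $D(B)$ is the vertex-edge incidence matrix of a path, whose vertices $(1)_j$ appear in the order of the $g_j$.
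\item[(D5)] If $\ld$ is $\ell$-regular, and some column of $\ld$ contains a hook length divisible by $\ell$ and one not divisible by $\ell$, then $S^\ld$ is reducible \cite{jm}.
\end{itemize}

A \emph{coordinate subspace} of the row space is one spanned by unit vectors. By (D1), the rows labeled by a set which is closed upwards in the dominance order span a coordinate subspace. By (D2), the same holds for sets closed downwards.

\subsection{Symmetric Functions}
We use plethystic notation; see \cite{m} for the formulae quoted below. Let $\F$ be the degree $w$ part of $\Ld[X_1]\otimes\cdots\otimes\Ld[X_\ell]$ over $\Q$, with its orthonormal basis $s_\uld=\prod_i s_{\ld^{(i)}}[X_i]$. Put $P_r=\sum_ip_r[X_i]$ and
\[
L=\{f\in\F\mid P_r^\perp f=0\mbox{ for all }r\ge1\}.
\]
This is the space of polynomials of degree $w$ in the $p_r[X_i-X_k]$. The orthogonal projection $\Pi:\F\to L$ is the substitution
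\[
X_i\mapsto Y_i=X_i-\tau(X_1+\cdots+X_\ell),\qquad \tau=1/\ell,
\]
where scalars act linearly on power sums.

By the Murnaghan-Nakayama rule, the map $s_\ld\mapsto\ep(\uld)s_\uld$ takes $p_{r\ell}^\perp$ to $P_r^\perp$. Define a linear map $d$ from $\F$ to the row space by
\[
d(s_\uld)=\ep(\uld)\cdot(\mbox{row $\uld$ of }D(B)).
\]
Then (D3) says that $\ker d=L^\perp$. Thus $d=d\,\Pi$, and $d$ maps $L$ isomorphically onto the row space.

\section{The Classification}

We say that two matrices \emph{agree} if they differ by a permutation of the rows and a permutation of the columns.

\begin{thm}\label{main}
Let $B$ and $B'$ be blocks of positive weight of Iwahori-Hecke algebras of symmetric groups, over arbitrary fields. Suppose that $D(B)$ and $D(B')$ agree. Then $B$ and $B'$ have the same quantum characteristic $\ell$ and the same weight $w$, and one of the following holds:
\begin{itemize}
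\item[(i)] $B'$ has the same type as $B$ or as $B^t$;
\item[(ii)] $(\ell,w)=(2,3)$, and both cores are nonempty.
\end{itemize}
\end{thm}

Let $\Og$ be a complete discrete valuation ring of characteristic zero, with algebraically closed residue field of characteristic $p$.

\begin{thm}\label{morita}
Let $B$ and $B'$ be blocks of positive weight of $\Og S_n$ and $\Og S_m$. The following are equivalent:
\begin{itemize}
\item[(a)] $B$ and $B'$ are Morita equivalent over $\Og$;
\item[(b)] $D(B)$ and $D(B')$ agree;
\item[(c)] $B$ and $B'$ have the same weight, and (i) or (ii) holds with $\ell=p$.
\end{itemize}
\end{thm}

Since (\ref{count}) is the number of types up to conjugation \cite{ri}, we have the following.

\begin{cor}
The number of Morita equivalence classes over $\Og$ of $p$-blocks of symmetric groups of weight $w\ge1$ is given by (\ref{count}), except that it is $2$ for $p=2$, $w=3$.
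\end{cor}

\begin{exa}
For $p=2$ and $w\ne3$ there are $w$ classes, represented by the cores $(k,k-1,\ldots,1)$ with $0\le k<w$. For $p=5$ and $w=2,3,4$ there are $26$, $147$ and $507$ classes. In each case, all these blocks have the same Cartan invariants and the same derived category.
\end{exa}

Theorem~\ref{main} is proved in sections \ref{short}--\ref{dist}, and Theorem~\ref{morita} in section~\ref{equiv}.

\section{The Shortest Relations}\label{short}

For $i\ne j$ and $0\le a\le w$ put
\[
u_{ij}(a)=h_a[X_i]\,h_{w-a}[-X_j]=(-1)^{w-a}s_{(a)_i(1^{w-a})_j},\qquad
m_{ij}=h_w[X_i-X_j]=\sum_{a=0}^wu_{ij}(a).
\]
Then $m_{ij}\in L$. We abbreviate $H_i=h_w[X_i]$ and $E_j=e_w[X_j]$. The \emph{support} of $f\in\F$ is the set of $\uld$ occurring in it. The lower bound in the next proposition is known \cite{ri,bu}; what we need is the case of equality.

\begin{prp}\label{minimal}
The support of a nonzero $f\in L$ has at least $w+1$ elements. If it has exactly $w+1$, then $f$ is a multiple of some $m_{ij}$.
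\end{prp}

\begin{pff}
The operator $\sum_rp_rp_r^\perp$ on $\Ld$ is multiplication by the degree. Hence
\[
\sum_rP_rP_r^\perp=w+A\quad\mbox{on }\F,\qquad A=\sum_r\sum_{i\ne k}p_r[X_k]\,p_r[X_i]^\perp .
\]
The matrix of $A$ has entries $0,\pm1$. Call $\uld,\umu$ adjacent if their entry is nonzero, that is, if one arises from the other by removing a rim hook from one component and adding one of the same size to a different component. We have $Af=-wf$. So an element of the support whose coefficient has maximal absolute value has at least $w$ neighbors in the support. If the support has $w+1$ elements, then all coefficients have the same absolute value, and any two elements are adjacent. Assume this from now on.

For each $i$, the function $f$ is recovered from $f|_{X_i=0}$ by the substitution $X_k\mapsto X_k-X_i$. Therefore
\begin{equation}\label{empty}
\mbox{for each $i$, some element of the support has $\ld^{(i)}=\emptyset$.}
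\end{equation}
Consider the $w+1$ vectors $(|\ld^{(1)}|,\ldots,|\ld^{(\ell)}|)$. Their pairwise differences are nonzero multiples of vectors $\mathbf e_i-\mathbf e_k$.

Suppose that they are collinear. By (\ref{empty}), only two components $i,j$ are used, and $|\ld^{(i)}|$ takes each value $0,\ldots,w$ once. So $f|_{X_j=0}$ is a multiple of a single $s_\mu[X_i]$, and $\mu$ has rim hooks of all sizes $1,\ldots,w$. Then $\mu$ is a row or a column. Hence $f$ is a multiple of $m_{ij}$ or of $e_w[X_i-X_j]=\pm m_{ji}$.

Suppose that they are not collinear, so $w\ge2$. Two non-parallel differences from a common point must be of the form $r(\mathbf e_i-\mathbf e_k)$ and $r(\mathbf e_i-\mathbf e_l)$, with the same $r\ne0$. Comparison with these two shows that every other difference from that point is $r(\mathbf e_i-\mathbf e_m)$ for some $m$. So the vectors are $v-r\mathbf e_m$ for $m$ in a set $I$ of size $w+1$. If $r<0$, then (\ref{empty}) gives $v=0$. The terms of $f$ then lie in distinct single alphabets, and $P_1^\perp f\ne0$. If $r>0$, then (\ref{empty}) gives $v=r\sum_{m\in I}\mathbf e_m$, whence $r=1$ and
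\[
f=\sum_{m\in I}c_m\prod_{k\in I\setminus\{m\}}p_1[X_k].
\]
Now $P_1^\perp f=0$ requires $c_m+c_k=0$ for all $m\ne k$. This is impossible since $|I|\ge3$.
\end{pff}

From now until the end of section~\ref{dist}, suppose that $D(B)$ and $D(B')$ agree. By Proposition~\ref{minimal}, the weights are equal. The number of rows is the number of $\ell$-multipartitions of $w$, so the quantum characteristics are equal too. There is only one type if $w=1$, so let $w\ge2$. Data attached to $B'$ carry a prime.

We label the runners of $B$ so that $g_1>\cdots>g_\ell$. If runner $\ell$ is isolated, we may decrease $g_\ell$ by any multiple of $\ell$ without changing the type; in that case we take $g_{\ell-1}-g_\ell$ as large as needed later.

Identify the columns of the two matrices. The matching of the rows gives a signed permutation $\Phi$ of the basis $\{s_\uld\}$ such that $d'\Phi=\eta d$ with $\eta=\pm1$. We allow both signs so that $\Phi$ may be replaced by $-\Phi$. Then $\Phi$ preserves $L$, commutes with $\Pi$, and permutes the lines $\Q m_{ij}$.

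\begin{lem}\label{transfer}
If $\Phi\Pi s_\uld=\Pi s_\uld$, then row $\uld$ is the same in $D(B)$ and $D(B')$, and $\ep'(\uld)=\eta\,\ep(\uld)$.
\end{lem}

\begin{pff}
We have $d'(s_\uld)=d'(\Phi\Pi s_\uld)=\eta\,d(s_\uld)$, and rows are nonzero and nonnegative.
\end{pff}

The Cauchy identity gives, for $f\in\F$,
\begin{equation}\label{eval}
\sum_a\la\Pi f,u_{ij}(a)\ra\,x^ay^{w-a}=f\big[\,X_k=\delta_{ki}x-\delta_{kj}y-\tau(x-y)\,\big].
\end{equation}
In particular, by the hook-content formula,
\begin{equation}\label{ratio}
\la\Pi s_\uld,H_i\ra=\rho(\ld^{(i)})\prod_ks_{\ld^{(k)}}[-\tau]\ne0,\qquad
\rho(\ld)=\frac{s_\ld[1-\tau]}{s_\ld[-\tau]}=\prod_{s}\Big(-\frac{\ell\alpha_s+\ell-1}{\ell\beta_s+1}\Big),
\end{equation}
where $(\alpha_s|\beta_s)$ are the Frobenius coordinates of $\ld$. Note that $\rho(\ld)$ is negative exactly when the Frobenius rank is odd, and that $\rho((a))=1-\ell a$ for $a\ge0$.

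\begin{prp}\label{normal}
Let $\ell\ge3$ and $(\ell,w)\ne(3,2)$. After relabeling the runners of $B'$, and possibly replacing $B'$ by its conjugate and $\Phi$ by $-\Phi$, we may assume that $\Phi$ fixes all $u_{ij}(a)$ and all $s_{(a)_i(c)_k}$.
\end{prp}

\begin{pff}
Each of $H_i,E_j$ occurs in $\ell-1$ of the $m_{ij}$. Any other term occurs in just one of them if $w\ge3$, and in two if $w=2$. So $\Phi$ permutes the $H_i$ and $E_j$ up to sign. It preserves the graph on them in which $H_i$ is joined to $E_j$ for $i\ne j$. This bipartite graph is connected, and its automorphism group is generated by the permutations of the indices and the exchange $H_i\leftrightarrow E_i$. These are realized by relabeling and by conjugation. We may therefore assume that $\Phi$ fixes each $H_i$ and $E_j$ up to sign, and so $\Phi m_{ij}=\pm m_{ij}$. By connectedness these signs are all equal, and we make them positive.

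If $\Phi s_\uld=\pm s_\umu$, then (\ref{ratio}) shows that
\begin{equation}\label{prop}
(\rho(\ld^{(1)}):\cdots:\rho(\ld^{(\ell)}))=(\rho(\mu^{(1)}):\cdots:\rho(\mu^{(\ell)})).
\end{equation}
Now $\Phi$ permutes the terms $u_{ij}(a)$ of $m_{ij}$. Comparing component $i$ with an empty third component in (\ref{prop}), we see that it fixes each of them.

Next let $\uld=(a)_i(c)_k$ with $a,c\ge1$, let $\Phi s_\uld=\pm s_\umu$, and choose $j\ne i,k$. The derivative of (\ref{eval}) with respect to $y$ at $x=y=1$ is
\[
v_{ij}(f)=\sum_{r,l}(\tau-\delta_{lj})\,\big(p_r[X_l]^\perp f\big)\big[X_i=1,\ X_j=-1,\ \mbox{all others }0\big].
\]
As $\Phi$ fixes the $u_{ij}(a)$, we have $v_{ij}(s_\umu)=\pm v_{ij}(s_\uld)=\pm\tau$. Hence one can remove a rim hook from one component of $\umu$ so as to leave a row on runner $i$, a column on runner $j$ (either may be empty), and nothing else. The same holds with $k$ in place of $i$. In particular, $\mu^{(i)}$ and $\mu^{(k)}$ are hooks or empty. By (\ref{prop}),
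\[
\rho(\mu^{(i)})=(1-\ell a)\rho(\mu^{(j)}),\qquad \rho(\mu^{(k)})=(1-\ell c)\rho(\mu^{(j)}).
\]
These two numbers have the same sign, so $\mu^{(i)}$ and $\mu^{(k)}$ are both empty or both nonempty.

If both are nonempty, then both are rows, $\mu^{(j)}$ is a column, and the other components are empty. As $\rho(\mu^{(j)})>0$, the column is empty, and it follows that $\umu=\uld$.

If both are empty, then $a=c=w/2$ and $\rho(\mu^{(j)})=1/(1-\ell a)<0$. Since $\mu^{(j)}$ has rank at most $2$, it is a hook $(\alpha|\beta)$, and $\ell\beta+1\ge(\ell a-1)(\ell-1)$. This gives $\beta\ge a(\ell-1)-1\ge w-1$, so $s_\umu=E_j$. But $E_j$ is fixed by $\Phi$, a contradiction.

Thus $\Phi s_\uld=\pm s_\uld$, and the sign is positive because $\la\Pi s_\uld,H_1\ra\ne0$.
\end{pff}

\section{The Order of the Runners}\label{order}

We begin with two lemmas about an arbitrary block.

\begin{lem}\label{unit}
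If runner $i$ is the top runner, then row $(w)_i$ is a unit vector. Conversely, if this row is a unit vector, then runner $i$ is either the top runner or an isolated bottom runner. The same holds for $(1^w)_i$, with top and bottom exchanged.
\end{lem}

\begin{pff}
For the top runner, $(w)_i$ is the only partition in the block with the longest possible first row, so (D1) applies.

Let $i$ be neither the top runner nor an isolated bottom runner. A partition is $\ell$-singular exactly when some gap is followed by $\ell$ consecutive beads. For $(w)_i$, the last of these beads would be the one which has moved, at $g_i+(w-1)\ell$. This would force $n_{ik}\ge w$ for all $k\neq i$. So $(w)_i$ is $\ell$-regular. The gap at $g_i-\ell$ precedes both the moved bead and the last bead of the top runner. The corresponding column has the hook length $w\ell$ and a hook length not divisible by $\ell$, and (D5) applies. The last assertion follows by conjugation.
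\end{pff}

For a given runner $i$, put $\nu_j=(w-1)_i(1)_j$ for $j\ne i$, and $\nu_i=(w-1,1)_i$.

\begin{lem}\label{path}
Let $\ell\ge3$ and $w\ge2$, let $i$ be the top runner, and let $S=\{j\mid g_j>g_i-\ell\}$. The rows $(w)_j$, $j\in S$, span a coordinate subspace $V_0$. Together with the rows $\nu_j$ they span a coordinate subspace $V$. Modulo $V_0$, the rows $\nu_j$ form the incidence matrix of a path, whose vertices $j$ appear in the decreasing order of the numbers $g_j-\delta_{ij}\ell$.
\end{lem}

\begin{pff}
Put $x=g_i+(w-2)\ell$. The partitions in the block whose last bead lies beyond $x$ are the $(w)_j$ with $j\in S$. Those whose last bead is at $x$ are the $\nu_j$. This gives the first two assertions. Deleting the bead at $x$ removes the first row, and turns the $\nu_j$ into the partitions of the block of weight one with first gaps $g_j-\delta_{ij}\ell$. At most one of the $\ell-1\ge2$ positions just before $x$ is occupied, so the deletion does not affect $\ell$-regularity. Now apply (D4).
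\end{pff}

We return to $B$ and $B'$, normalized as in Proposition~\ref{normal}. From $\Pi P_1=0$ we get $\Pi H_i+\sum_j\Pi s_{\nu_j}=0$. So by Lemma~\ref{transfer}, all rows $(w)_j$, $(1^w)_j$ and $\nu_j$ are the same in the two matrices, for every choice of $i$.

\begin{prp}\label{orders}
Either $g'_1>\cdots>g'_\ell$, or else $g'_1<\cdots<g'_\ell$ and runner $1$ is isolated in both blocks.
\end{prp}

\begin{pff}
\emph{Case 1: runner $1$ is the top runner of $B'$.} Row $(1^w)_\ell$ is a unit vector, so by Lemma~\ref{unit} runner $\ell$ is the bottom runner of $B'$.

Take $i=1$. We claim that the rows $(w)_j$ for all $j$, together with the rows $\nu_j$ for $j\ne1$, are linearly independent. Consider a relation among the $h_w[Y_j]$ and the $h_{w-1}[Y_1]p_1[Y_j]$, $j\neq 1$. Setting $Y_1=0$ leaves a relation $\sum_{j\ge2}c_jh_w[Y_j]=0$ in alphabets subject only to $\sum_{j\ge2}Y_j=0$. The terms in $p_w$ show that the $c_j$ are all equal. They vanish, because $\sum_{j\ge2}p_1[Y_j]p_{w-1}[Y_j]\ne0$. In the original relation, the terms in $p_w$ now remove $h_w[Y_1]$, and the $p_1[Y_j]$ with $j\neq1$ are independent. This proves the claim.

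Apply Lemma~\ref{path} to both blocks. By the claim, $V\cap V_0'\subseteq V_0$ and $V'\cap V_0\subseteq V_0'$. Hence the same columns occur as edges of the two paths, and the paths coincide up to orientation. The path of $B$ reads
\[
2,\ldots,s,\ 1,\ s+1,\ldots,\ell,\qquad\mbox{where }S=\{1,\ldots,s\}.
\]
The path of $B'$ ends with $\ell$ or with $1$. If it were the reverse of the path of $B$, we would have $s=1$, since $\ell\ne2$. It would then read $\ell,\ldots,2,1$, making runner $2$ the bottom runner of $B'$, which is false. So the orientations agree, and $g'_1>\cdots>g'_\ell$.

\emph{Case 2: runner $1$ is not the top runner of $B'$.} Apply Lemma~\ref{unit} to the rows $(w)_j$. The top runner of $B'$ is $\ell$, and this runner is isolated in $B$. Likewise, runner $1$ is an isolated bottom runner of $B'$. The rows $(1^w)_1$ and $(1^w)_\ell$ then show that runner $1$ is isolated in $B$ and runner $\ell$ is isolated in $B'$.

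Apply Lemma~\ref{path} to $B'$ with $i=\ell$. Here $V_0'$ is spanned by row $(w)_\ell$, and the path runs from $\ell$ to $1$ in the decreasing order of the $g_j'$. For $2\le t<\ell$ let
\[
U_t=\{\uld\mid |\ld^{(\ell)}|=w\}\ \cup\ \{\uld\mid |\ld^{(\ell)}|=w-1,\ \ld^{(j)}=(1)\mbox{ for some }t\le j<\ell\}.
\]
This set is closed downwards in $B$. To see this, put $\theta=g_\ell+w\ell$ and sum the convex function $\max(0,x-\theta)^2$ over the beads $x$. The sum is monotone for the dominance order. Moves on runner $\ell$ do not change it. Since $g_{\ell-1}-g_\ell$ is large, a move from $x$ to $x+\ell$ on another runner adds $2\ell(x-\theta)+\ell^2$, and any two such moves add more than any single one. So $U_t$ is the set where the sum is at most a suitable constant.

The rows $U_t$ of $D(B)$ therefore span a coordinate subspace $W_t$. Under $d$ it corresponds to
\[
\Ld_w[Y_\ell]+\sum_{t\le j<\ell}\Ld_{w-1}[Y_\ell]\,p_1[Y_j],
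\]
where $\Ld_u$ is the part of $\Ld$ of degree $u$. The subspace $V'$ corresponds to the span of $h_w[Y_\ell]$ and the $h_{w-1}[Y_\ell]p_1[Y_j]$, $2\le j\le\ell$. The alphabets $Y_2,\ldots,Y_\ell$ are independent. Hence the coordinate subspace $W_t\cap V'$ is spanned by the rows $(w)_\ell$ and $\nu_t,\ldots,\nu_\ell$. This means that the vertices $t,\ldots,\ell$ of the path are incident with only $\ell-t+1$ edges. As the end $1$ is not among them, they form an initial segment. This holds for every $t$, so $g'_\ell>\cdots>g'_1$.
\end{pff}

\section{The Distances}\label{dist}

We now complete the proof of Theorem~\ref{main}.

\subsection{The General Case}
Let $\ell\ge3$ and $(\ell,w)\ne(3,2)$. By Proposition~\ref{normal} and Lemma~\ref{transfer},
\begin{equation}\label{same}
\ep'((a)_i(c)_k)=\eta\,\ep((a)_i(c)_k)\qquad(i\ne k,\ a+c=w).
\end{equation}
The theorem in this case follows from Proposition~\ref{orders} and the next two lemmas.

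\begin{lem}\label{direct}
If $g'_1>\cdots>g'_\ell$, then $B'$ has the same type as $B$.
\end{lem}

\begin{pff}
The sign of $(w)_1$ is positive in both blocks, so $\eta=1$. Suppose that the types differ, and let $i$ be minimal such that they differ at some $(i,k)$ with $k<i$. Among these $k$, choose one for which $a=\min(n_{ik},n'_{ik})$ is smallest. Then $1\le a<w$; put $c=w-a$. By our choices, $R_k(c)=R'_k(c)$ and $R_i(a)=R'_i(a)$. But the bracket in Lemma~\ref{signs} is $1$ for one block and $0$ for the other. This contradicts (\ref{same}).
\end{pff}

\begin{lem}\label{reverse}
If $g'_1<\cdots<g'_\ell$ and runner $1$ is isolated in both blocks, then $B'$ has the same type as $B^t$.
\end{lem}

\begin{pff}
For $k<i$ put $\bar n_{ik}=n'_{ki}$. These numbers give the type of the conjugate of $B'$. So we must show that $\min(n_{ik},w)=\min(\bar n_{ik},w)$.

We have $R_1(c)=0$ and $R_1'(c)=c(\ell-1)$ for $c\le w$. Applying (\ref{same}) to $(w)_1$ gives $\eta=(-1)^{w(\ell-1)}$. Applying it to $(a)_i(c)_1$, where the brackets vanish, then gives
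\begin{equation}\label{lin}
R_i(a)+R_i'(a)\equiv a(\ell-1)\pmod2\qquad(0\le a\le w).
\end{equation}
This also holds for $i=1$. Now fix $k<i$ and write $n=n_{ik}$, $\bar n=\bar n_{ik}$. By (\ref{same}) and (\ref{lin}), the brackets for $(a)_i(c)_k$ are equal in the two blocks. In other words, the intervals of integers
\[
\{a\mid n\le a<(w+n)/2\}\qquad\mbox{and}\qquad\{a\mid (w-\bar n)/2<a\le w-\bar n\}
\]
coincide. The first is nonempty exactly when $n<w$, and the second exactly when $\bar n<w$. So the two blocks have the same near pairs. For a near pair, comparison of the endpoints gives
\[
2n+\bar n,\ \ n+2\bar n\ \in\ \{w+1,w+2\}.
\]
If $3\nmid w$, this forces $n=\bar n$, and we are done.

If $3\mid w$, it forces $n+\bar n=\sigma$, where $\sigma=2w/3+1\ge3$. We show that there are then no near pairs. The differences $R_i(w)-R_i(w-1)$ and $R'_i(w)-R'_i(w-1)$ together count the runners far from runner $i$. So by (\ref{lin}), each runner is near an even number of others. Let $k$ be the first runner which is near another. Then $k$, $k+1$ and $k+2$ are pairwise near. We have
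\[
n_{k+2,k}\ge n_{k+2,k+1}+n_{k+1,k}-1,
\]
and the same inequality for $\bar n$. Adding them gives $\sigma\ge2\sigma-2$, a contradiction.
\end{pff}

\subsection{Two Runners}
Let $\ell=2$ and $w\ge4$, and label the runners of $B'$ so that $g_1'>g_2'$. The type of $B$ is the single number $n=\min(n_{21},w)$. Here $Y_2=-Y_1$, and
\[
\Pi u_{12}(a)=h_a[Y_1]h_{w-a}[Y_1],\qquad \Pi u_{21}(a)=h_a[Y_2]h_{w-a}[Y_2].
\]

\begin{lem}\label{legendre}
Let $G(a,c)=\la\Pi u_{12}(a),u_{12}(c)\ra$. A permutation of $\{0,\ldots,w\}$ which preserves $G$ also preserves the function $(2a-w)^2$.
\end{lem}

\begin{pff}
Put $x=e^z$ and $y=e^{-z}$ in (\ref{eval}). We obtain
\[
\sum_cG(a,c)e^{z(2c-w)}=Q_a(z)Q_{w-a}(z),\qquad Q_a(z)=\sum_i4^{-i}\binom{2i}{i}\binom{a+i}{2i}(2\cosh z-2)^i ,
\]
where $Q_a(z)=h_a[(x+y)/2]$ is the Legendre polynomial in $\cosh z$. The coefficient of $z^{2r}$ on the right is a polynomial in $a$ of degree $2r$, invariant under $a\mapsto w-a$. Its leading coefficient is
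\[
\sum_{i+j=r}\frac{1}{4^r\,i!^2j!^2}=\frac{1}{4^r\,r!^2}\binom{2r}{r}.
\]
Hence $G$ acts triangularly on the functions $(2a-w)^{2r}$, $0\le2r\le w$, with the distinct eigenvalues $16^{-r}\binom{2r}{r}^2$. It kills the functions which are odd under $a\mapsto w-a$. So $1/4$ is a simple eigenvalue, with an eigenvector of the form $(2a-w)^2-\mbox{const}$. The permutation takes this vector to plus or minus itself. Since $w\ge4$, the function $(2a-w)^2$ has at least three values, with strictly increasing gaps. This excludes the minus sign.
\end{pff}

The map $\Phi$ either preserves or exchanges the lines $\Q m_{12}$ and $\Q m_{21}$. Suppose that it exchanges them. Apply Lemma~\ref{legendre} to $\Phi$ followed by $X_1\leftrightarrow X_2$. We find that $\Phi$ exchanges $\Pi H_1$ and $\Pi H_2$ up to sign. So row $(w)_2$ is a unit vector in both matrices, and $n=n'=w$ by Lemma~\ref{unit}.

Suppose that $\Phi$ preserves both lines. Replacing $\Phi$ by $-\Phi$ if necessary, we may assume that $\Phi m_{21}=m_{21}$. By Lemma~\ref{legendre}, which holds equally for $u_{21}$, the map $\Phi$ fixes every $\Pi u_{21}(a)$. By the Jacobi-Trudi formula, it also fixes $\Pi s_{(a,b)_2}$. Let $a+b=w$ with $0\le b\le w/2$. Counting jumps, we find
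\begin{align*}
\ep((a,b)_2)&=(-1)^{\min(a,n)+\min(b,n+1)},\\
\ep((a)_2(1^b)_1)&=(-1)^{\min(a,n)+b+\min(b,n+1)+[a\le n<w]}.
\end{align*}
For the second formula, move the bead on runner $2$ first. The beads on runner $1$ then pass the positions $g_2+2(n_{21}-1-j)$ for $0\le j<b$. Such a position is occupied exactly when $j\ge n_{21}+1$ or $j=n_{21}-a$.

Both signs are the same for $B$ and $B'$ up to the factor $\eta$, by Lemma~\ref{transfer}. Their product shows that $[w-b\le n<w]=[w-b\le n'<w]$ for $0\le b\le w/2$. This gives $n=n'$ if either number lies in the range $w/2\le n<w$. Otherwise consider the first sign. It is constant in $b$ if $n=w$. If $n<w/2$, it is $(-1)^{n+\min(b,n+1)}$, which is not constant, and its sign changes determine $\min(n+1,\lfloor w/2\rfloor)$.

It remains to separate $n=\lfloor w/2\rfloor-1$ from $n'=\lfloor w/2\rfloor$, or the reverse. We have $\Phi m_{12}=\pm m_{12}$, so $\Phi\Pi H_1=\pm\Pi H_1$ by Lemma~\ref{legendre}. The sign is positive, because $\Phi\Pi H_2=\Pi H_2$ and $\la\Pi H_1,H_2\ra\ne0$. Hence $\eta=1$, since $(w)_1$ has positive sign in both blocks. The first sign at $b=0$ now gives $n\equiv n'\pmod 2$. Thus $n=n'$ in all cases.

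\subsection{The Small Cases}
Call $m_{ij}$ \emph{pure} for $B$ if its coefficients in the basis $\{\ep(\uld)s_\uld\}$ all have the same sign. Then $\Phi$ matches the pure elements for $B$ with those for $B'$, up to sign, and it preserves the intersections of their supports.

Let $\ell=2$ and $w\in\{2,3\}$. We have
\[
\ep((a)_1(1^b)_2)=(-1)^{b+[n=1,\ a\ge1,\ b\ge1]},
\]
so $m_{12}$ is pure exactly when $n\ge2$. The formula for $\ep((a)_2(1^b)_1)$ above holds for all $a+b=w$, and shows that $m_{21}$ is pure for $n\ge2$ as well. So both are pure exactly when the core is nonempty. This settles $w=2$, and gives (i) or (ii) for $w=3$.

Finally, let $(\ell,w)=(3,2)$. There are four types up to conjugation. The signs are given by Lemma~\ref{signs} and its conjugate, and the result is as follows.

\begin{center}
\begin{tabular}{|c|l|l|}\hline
Type $(n_{21},n_{32},n_{31})$&Pure elements&Their supports\\ \hline
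$(1,1,1)$&$m_{13},\,m_{31}$&meet\\
$(1,2,2)$&$m_{21},\,m_{32}$&are disjoint\\
$(1,1,2)$&$m_{21},\,m_{31},\,m_{32}$&\\
$(2,2,2)$&$m_{12},\,m_{21},\,m_{23},\,m_{32}$&\\ \hline
\end{tabular}
\end{center}

\noindent The four types are thereby distinguished, and Theorem~\ref{main} is proved.

\section{Morita Equivalences}\label{equiv}

We now prove Theorem~\ref{morita}. A Morita equivalence over $\Og$ preserves the decomposition matrix, so (a) implies (b). By Theorem~\ref{main}, (b) implies (c). In case (i), the blocks are Morita equivalent by \cite{sc,pu} and the sign automorphism. In case (ii), there are two types, with cores $(1)$ and $(2,1)$. Thus the theorem follows from the next lemma, which establishes over $\Og$ the coincidence mentioned in the introduction.

\begin{lem}
For $p=2$, the principal block $B$ of $\Og S_7$ is Morita equivalent to the block $B'$ of $\Og S_9$ with core $(2,1)$.
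\end{lem}

\begin{pff}
Let $b$ and $b'$ be the blocks of $\Og A_7$ and $\Og A_9$ which they cover. Both have dihedral defect groups of order $8$. Their characters are the restrictions of those in the table, and their decomposition matrices agree as shown. The columns $z$ and $z'$ give the content sums.

\begin{center}
\begin{tabular}{|l|r|l|r|c|r|r|}\hline
$S_7$&$z$&$S_9$&$z'$&Row&$y$&$K$\\ \hline
$(7)$&$21$&$(8,1)$&$27$&$1\ 0\ 0$&$-9/7$&$105$\\
$(5,2)$&$9$&$(6,3)$&$15$&$0\ 1\ 0$&$5/3$&$15$\\
$(5,1^2)$&$7$&$(6,1^3)$&$9$&$1\ 1\ 0$&$-9/7$&$-7$\\
$(3^2,1)$&$1$&$(4,3,2)$&$3$&$1\ 0\ 1$&$-3$&$5$\\
$(4,2,1)$&$3$&$(4,3,1^2)$&$1$&$1\ 1\ 1$&$-1/3$&$-3$\\ \hline
\end{tabular}
\end{center}

Blocks with dihedral defect groups of order $8$ and three simple modules are determined up to Morita equivalence by their decomposition matrices, over the residue field by \cite{er} and over $\Og$ by \cite{ei}. So $b$ and $b'$ have a common basic algebra $b_0$. The characters correspond as in the table, since the matrix has no nontrivial symmetry.

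Let $z\in Z(B)$ and $z'\in Z(B')$ be given by the class sums of transpositions. They act by the content sums, which are odd, so they are units. Hence $B\cong b[T]/(T^2-z^2)$, which is Morita equivalent to $b_0[T]/(T^2-z^2)$, and similarly for $B'$. It suffices to find a unit $y\in Z(b_0)=Z(b)$ with $z'^2=y^2z^2$.

The values $y$ in the table satisfy this equation. They are congruent modulo $8$ to the values $K$ of the class sum of double transpositions of $A_7$. Since $8e_\chi\in Z(b)$ for each primitive central idempotent $e_\chi$, we have $y\in Z(b)$. It is a unit because its values are.
\end{pff}

\begin{rmk}
For odd $p$, the equivalences of Scopes and the sign automorphism preserve source algebras; see \cite{pu}. So two blocks of symmetric groups which are Morita equivalent over $\Og$ have isomorphic source algebras.
\end{rmk}

For $q$-Schur algebras the Cartan matrix determines the decomposition matrix, and we can work over a field.

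\begin{cor}\label{schur}
Fix a field and a parameter $q$ of quantum characteristic $\ell$. Let $w\ge1$ and $(\ell,w)\ne(2,3),(3,2)$. Two blocks of weight $w$ of $q$-Schur algebras $S_q(n,n)$ and $S_q(m,m)$ are Morita equivalent if, and only if, they have the same type.
\end{cor}

\begin{pff}
Blocks of the same type are Morita equivalent by the Schur algebra version of Scopes's theorem \cite[\S7.6]{cr}.

Conversely, the Cartan matrix is $C=\Delta^t\Delta$, where the decomposition matrix $\Delta$ is square, nonnegative and unitriangular. Some diagonal entry $c_{\mu\mu}$ is $1$. For any such $\mu$, column $\mu$ of $\Delta$ is a unit vector, so row $\mu$ of $\Delta$ equals row $\mu$ of $C$. Subtracting the contribution of this row and repeating, we recover $\Delta$. A Morita equivalence thus identifies the two matrices $\Delta$ by a single bijection of the labels.

Choose the labeling for which the $\ell$-regular columns of $\Delta$ form $D(B)$. These are the columns of the projective modules which are also injective \cite{do}. Hence $D(B)$ and $D(B')$ agree, by a matching of the rows which preserves $\ell$-regularity. If $\ell=2$ or $w=1$, every type is self-conjugate, and Theorem~\ref{main} applies.

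Otherwise, consider the normalization in Proposition~\ref{normal}. It matches the $\ell$-regular partition $(w)_1$ of $B$ with $(w)_1$. Suppose that $B'$ was conjugated and Lemma~\ref{direct} applies. Then the matching partition in the original $B'$ is $(1^w)_j$ for the bottom runner $j$. Suppose that $B'$ was not conjugated and Lemma~\ref{reverse} applies. Then it is $(w)_j$ for an isolated bottom runner $j$. Both of these partitions are $\ell$-singular, so neither case occurs. In the two remaining cases, the original blocks have the same type.
\end{pff}

\begin{thebibliography}{99}
\bibitem{ar} S.~Ariki, On the decomposition numbers of the Hecke algebra of $G(m,1,n)$, J. Math. Kyoto Univ. 36 (1996).
\bibitem{bh} C.~Bessenrodt and D.~Hill, Cartan invariants of symmetric groups and Iwahori-Hecke algebras, arXiv:0809.4457.
\bibitem{bu} C.~Bessenrodt and K.~Uno, Character relations and simple modules in the Auslander-Reiten graph of the symmetric and alternating groups and their covering groups, Algebr. Represent. Theory 4 (2001).
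\bibitem{cr} J.~Chuang and R.~Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, Ann. of Math. 167 (2008).
\bibitem{do} S.~Donkin, \emph{The $q$-Schur algebra}, Cambridge University Press, 1998.
\bibitem{ei} F.~Eisele, $p$-adic lifting problems and dihedral defect groups, J. Algebra 356 (2012).
\bibitem{en} M.~Enguehard, Isom\'etries parfaites entre blocs de groupes sym\'etriques, Ast\'erisque 181--182 (1990).
\bibitem{er} K.~Erdmann, \emph{Blocks of tame representation type and related algebras}, Lecture Notes in Math. 1428, Springer, 1990.
\bibitem{ev} A.~Evseev, Generalised Cartan invariants of symmetric groups, arXiv:1210.2679.
\bibitem{h} D.~Hill, Elementary divisors of the Shapovalov form on the basic representation of Kac-Moody algebras, arXiv:math/0610376.
\bibitem{ja} G.~James, The decomposition matrices of $GL_n(q)$ for $n\le10$, Proc. London Math. Soc. 60 (1990).
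\bibitem{jm} G.~James and A.~Mathas, A $q$-analogue of the Jantzen-Schaper theorem, Proc. London Math. Soc. 74 (1997).
\bibitem{jo} T.~Jost, Morita equivalence for blocks of Hecke algebras of symmetric groups, J. Algebra 194 (1997).
\bibitem{kor} B.~K\"ulshammer, J.~B.~Olsson and G.~R.~Robinson, Generalized blocks for symmetric groups, Invent. Math. 151 (2003).
\bibitem{llt} A.~Lascoux, B.~Leclerc and J.-Y.~Thibon, Hecke algebras at roots of unity and crystal bases of quantum affine algebras, Comm. Math. Phys. 181 (1996).
\bibitem{m} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{ma} A.~Mathas, \emph{Iwahori-Hecke algebras and Schur algebras of the symmetric group}, Amer. Math. Soc., 1999.
\bibitem{pu} L.~Puig, On Joanna Scopes' criterion of equivalence for blocks of symmetric groups, Algebra Colloq. 1 (1994).
\bibitem{ri} M.~J.~Richards, Some decomposition numbers for Hecke algebras of general linear groups, Math. Proc. Cambridge Philos. Soc. 119 (1996).
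\bibitem{sa} B.~Sambale, Morita equivalent blocks of symmetric groups, SIGMA 14 (2018).
\bibitem{sc} J.~Scopes, Cartan matrices and Morita equivalence for blocks of the symmetric groups, J. Algebra 142 (1991).
\end{thebibliography}

\end{document}
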